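\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\var}{\operatorname{var}}

\title{Coin Flipping with Any Non-Trivial Bias \\ and One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study two-party coin-flipping protocols that promise very little: an honest party beats an efficient cheater with probability at least $\varepsilon = 1/\mathrm{poly}(n)$. Berman, Haitner and Tentes showed that for constant $\varepsilon$ this promise requires one-way functions, and left the general case as their main open question. Does every such non-trivial protocol require one-way functions?

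We prove the following, for any polynomial number of rounds.
\begin{itemize}
\item Against quantum polynomial time cheaters the answer is yes. Classical protocols with non-trivial post-quantum security exist if and only if post-quantum one-way functions exist.
\item Against classical quasi-polynomial time cheaters the answer is also yes. Moreover, if there are no ordinary one-way functions, a classical cheater wins with probability $1-\varepsilon$ in time $n^{O(\log(1/\varepsilon))}$.
\item This exponent is optimal for classical attacks that only have black-box access to the outcome function and to a predictor for honest play.
\end{itemize}
For protocols secure only against classical polynomial time we do not obtain one-way functions. We show that such protocols imply either one-way functions or a superpolynomial quantum speedup, and hence $\textsf{PP} \not\subseteq \textsf{BPP}$. The previously known consequence was $\textsf{PSPACE} \not\subseteq \textsf{BPP}$.
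\end{abstract}

\newpage
\section{Introduction}
A basic goal of cryptography is to find the weakest assumption under which each task can be carried out. For encryption, signatures and commitments, it has long been known that one-way functions are necessary~\cite{IL}. Coin flipping is one of the oldest tasks of all~\cite{Blum}, and for it the picture is still incomplete.

In a coin-flipping protocol Alice and Bob exchange messages, and the transcript names one of them the winner. This is a finite zero-sum game, so with unlimited time one of the two can always win. A protocol is \emph{non-trivial} if computational limits make a noticeable difference, in the sense that every efficient cheater loses to an honest opponent with probability at least $\varepsilon = 1/\mathrm{poly}(n)$. Berman, Haitner and Tentes~\cite{BHT} derived one-way functions when $\varepsilon$ is a constant. They asked whether every non-trivial protocol yields them~\cite[Section 1.4]{BHT}.

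Without one-way functions, a cheater can predict the next message of an honest execution. There are two obstacles to exploiting this. The cheater cannot search the game tree for a perfect strategy. Also, by cheating he may steer the play to transcripts that honest parties rarely produce, where the predictor has no guarantee.

We begin by removing both obstacles with one potential function. It adds to the payoff the logarithm of the factor by which each party has reweighted the possible plays. It gives each party a strategy, and one of the two strategies loses with probability at most $\varepsilon$. Under either of them, an event of honest probability $\eta$ has probability at most $\sqrt{\eta}/\varepsilon$, so the predictor remains reliable.

What is left is to evaluate the potential. Its exponential is the effective resistance of an exponentially large series-parallel network, and a quantum computer can estimate it in time polynomial in $n$ and $1/\varepsilon$. This answers the question of~\cite{BHT} for post-quantum security.

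Next we replace the quantum computer by extra time. A classical algorithm approximates the potential with $O(\log(1/\varepsilon))$ nested rounds of sampling. This answers the question for quasi-polynomial security, and contains the theorem of~\cite{BHT} as the case of constant $\varepsilon$.

Our last result is a matching query lower bound. It shows that the remaining case, security against classical polynomial time only, cannot be settled by a better black-box use of the predictor.

\subsubsection*{Related Work}
Impagliazzo and Luby~\cite{IL} obtained one-way functions from protocols with negligible bias. Maji, Prabhakaran and Sahai~\cite{MPS} handled every non-trivial bias when the number of rounds is constant. For arbitrarily many rounds, Haitner and Omri~\cite{HO} reached bias about $0.207$ for strong coin flipping, and~\cite{BHT} reached every constant below $1/2$ by a recursive attack on a pruned protocol. We know of no later improvement. We borrow from~\cite{HO} the device of studying the execution in which both parties cheat. An analogous question for zero knowledge was recently studied in~\cite{CHKT}. Our protocols are always classical; with quantum messages, weak coin flipping needs no assumption~\cite{Mochon}.

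Our starting point is the work of Budinich and Fortnow~\cite{BF} on repeated Matching Pennies. They exploit an opponent with few random bits through a potential equal to the payoff minus the logarithm of the number of consistent seeds. For efficient players they turn the absence of one-way functions into a predictor for the next move. We follow the same plan, with a logarithmic term for each of the two players.

Several tools come from other areas. The recursion~\eqref{eq:value} is the usual one for entropy-regularized games; see for instance~\cite{Grill}. Jeffery and Kimmel~\cite{JK} relate game trees to effective resistance and use quantum resistance estimation~\cite{IJ} to choose moves, at a cost that depends on the resistance of the instance. Our series~\eqref{eq:series} is of the kind used by Eyre and Milton~\cite{EM} for composite materials. Section~\ref{sec:classical} combines policy iteration with two ideas from the theory of quadratic backward stochastic equations~\cite{Tev}: a norm of BMO type, and raising the final payoff in small steps. The lower bound follows the layered design of Zhan, Kimmel and Hassidim~\cite{ZKH}, who gain a logarithmic factor per layer where we gain a polynomial one. Its simulation step is in the style of~\cite{GLSS}.

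\medskip
Section~\ref{sec:background} fixes notation and builds the predictor. Section~\ref{sec:info} analyzes the potential without regard to running time. Sections~\ref{sec:quantum} and~\ref{sec:classical} give the quantum and classical attacks, and Section~\ref{sec:lower} proves the lower bound.

\section{Background and Definitions} \label{sec:background}

\subsection{Protocol Notation}
A \emph{protocol} is a pair of classical probabilistic polynomial time parties with private coins. On input $1^n$ they alternately send bits, $m = m(n)$ in total. The \emph{nodes} are the strings of length at most $m$. Those of length $m$ are \emph{leaves}, and the others are \emph{inner} nodes. We put $\sigma(u) = 1$ if Alice moves at $u$, and $\sigma(u) = -1$ if Bob does.

A polynomial time function $\chi$ maps leaves to $\{1,-1\}$. Alice wins on $1$ and Bob wins on $-1$. The honest outcome is uniform, although our attacks do not use this.

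A \emph{profile} $a$ gives a distribution $a(\cdot|u)$ on $\{0,1\}$ at every inner node. We write $P[a,a']$ for the law of the leaf when Alice follows $a$ and Bob follows $a'$. The probability of a node is the probability of passing through it. Statistical distance is denoted by $\Delta$.

Honest play is described by a profile $p^*$. Among the coin sequences of the party moving at $u$ that are consistent with its own earlier moves, $p^*(b|u)$ is the fraction that send $b$ (it is arbitrary if there are none). So if Alice follows $a$ against the honest Bob, the leaf has law $P[a,p^*]$. Let $\mu = P[p^*,p^*]$, and call a leaf $\ell$ \emph{valid} if $\mu(\ell) > 0$.

Our cheaters win with valid leaves. This covers protocols in which the parties compute their common output privately: let both announce it at the end, and note that on a valid leaf the announcements agree.

Throughout, $\C$ is one of three classes of uniform algorithms: classical probabilistic polynomial time, classical probabilistic time $2^{(\log n)^{O(1)}}$ (quasi-polynomial time), or quantum polynomial time.

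\begin{definition}[Non-trivial protocol]
A protocol is non-trivial against $\C$ if there is a $c$ such that every cheating Alice in $\C$, and every cheating Bob in $\C$, beats the honest opponent with probability at most $1 - n^{-c}$ for all large $n$.
\end{definition}

This is \emph{weak} coin flipping with bias $1/2 - n^{-c}$. Strong coin flipping implies it, so our attacks apply to both notions.

\subsection{One-Way Functions and Prediction}

\begin{definition}[One-way function]
A family of functions $f_n$, computable in classical polynomial time, is one-way against $\C$ if, for every $c$ and all large $n$, each algorithm in $\C$ finds a preimage of $f_n(x)$ for a uniform $x$ with probability less than $n^{-c}$.
\end{definition}

We use two standard results. Their reductions only run the adversary afresh on classical inputs, polynomially many times, so they hold for all three classes.

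\begin{theorem}[Yao~\cite{Yao}] \label{thm:yao}
Suppose no function is one-way against $\C$. Then for every polynomial time family $g_n$ and every $c$, some algorithm in $\C$ inverts $g_n$ on a uniform input with probability at least $1-n^{-c}$, for infinitely many $n$.
\end{theorem}

\begin{theorem}[\cite{Blum,Naor,HILL}] \label{thm:blum}
If some function is one-way against $\C$, then there is a protocol in which every cheater in $\C$ wins with probability at most $1/2 + n^{-\omega(1)}$.
\end{theorem}

We measure how well a profile $p$ predicts honest play by
\[
\err(p) = \sum_{u \text{ inner}} \mu(u)\, \big|p(1|u) - p^*(1|u)\big| .
\]
The next lemma is essentially due to Impagliazzo and Luby~\cite{IL}. We include a proof to show that it covers each class.

\begin{lemma} \label{lem:predict}
Suppose no function is one-way against $\C$. For every protocol and every $c$ there is an algorithm $S \in \C$ such that the profile $p(b|u) = \Pr(S(1^n,u) = b)$ has $\err(p) \le n^{-c}$ for infinitely many $n$.
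\end{lemma}

\begin{proof}
Let $x \in \{0,1\}^d$ be the coins of both parties, so that $N(u) = 2^d \mu(u)$ values of $x$ lead through $u$. Put $\gamma = n^{-c}/(8m)$ and $J = d + \lceil \log_2 (1/\gamma) \rceil$. For $1 \le i \le m$, $1 \le j \le J$ and an affine map $h:\mathbb{F}_2^d \to \mathbb{F}_2^J$, define
\[
g(x,i,j,h) = (u,j,h,h_j(x)).
\]
Here $u$ is the first $i$ bits of the transcript and $h_j$ is the first $j$ bits of $h$. Encode the indices so that each pair $(i,j)$ has probability at least $1/(4mJ)$. By Theorem~\ref{thm:yao}, some inverter fails with probability at most $\gamma/(4mJ)$ for infinitely many $n$. Fix such an $n$.

Let $w_j(u)$ be the probability that the inverter finds a preimage of $(u,j,h,z)$, for uniform $h$ and $z \in \{0,1\}^j$. For each $h$ at most $N(u)$ strings $z$ have a preimage, so $2^j w_j(u) \le N(u)$.

If $N(u) > 0$, take $j = \lceil \log_2 (N(u)/\gamma) \rceil$, and let $e(u)$ be the failure probability of the inverter on an output of $g$ conditioned to begin with $(u,j)$. Then $\sum_{|u| = i} \mu(u) e(u) \le \gamma$ for each $i$. A given $x$ leading through $u$ collides under $h_j$ with another such $x$ with probability at most $\gamma$. Hence, for this $j$,
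\[
2^j w_j(u) \ge N(u)\,(1 - \gamma - e(u)).
\]

On input $u$, the algorithm $S$ samples estimates $\hat w_j(v)$ for all $j$ and both children $v$ of $u$. With probability at least $1-\gamma$ all are accurate to within $\gamma^2$. It sets
\[
\hat N(v) = \max\Big\{0,\ \max_j 2^j\big(\hat w_j(v) - \gamma^2\big)\Big\}.
\]
When the estimates are accurate, $0 \le N(v) - \hat N(v) \le N(v)(5\gamma + e(v))$.

Finally $S$ outputs $1$ with probability $\hat p = \hat N(u1)/(\hat N(u0) + \hat N(u1))$, up to a rounding error of $\gamma$, where $0/0 = 0$. The quantity $N(u)\,|\hat p - p^*(1|u)|$ is at most the sum of $N(v) - \hat N(v)$ over the two children. Summing over $u$ gives $\err(p) \le m(6\gamma + 2\gamma) = n^{-c}$.
\end{proof}

\section{Information Theoretic Attacks} \label{sec:info}
In this section we ignore running time. Fix any profile $p$ and let $\nu = P[p,p]$. For a real function $Z$ on the nodes and an inner node $u$, define
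\[
\B Z(u) = \sigma(u) \ln \sum_b p(b|u)\, e^{\sigma(u) Z(ub)},
\qquad
q^Z(b|u) = p(b|u)\, e^{\sigma(u)\,(Z(ub) - \B Z(u))} .
\]
Then $q^Z$ is a profile in which Alice leans toward large values of $Z$ and Bob toward small ones. For $t \ge 0$ define $V_t$ by
\begin{equation} \label{eq:value}
V_t = t\chi \ \text{ at leaves}, \qquad V_t = \B V_t \ \text{ at inner nodes}.
\end{equation}

Fix $s \ge 2$, and write $V = V_{\ln s}$, $q = q^V$ and $R = e^V$. At a leaf $R$ is $s$ or $1/s$. At Alice's nodes it is the $p$-weighted arithmetic mean over the children, and at Bob's nodes it is the $p$-weighted harmonic mean. In particular $1/s \le R \le s$ everywhere. Let $r$ be the value of $R$ at the root.

\begin{lemma} \label{lem:potential}
Alice loses under $P[q,p]$ with probability at most $1/(rs)$, and Bob loses under $P[p,q]$ with probability at most $r/s$. Moreover, if $P$ is either of these two laws and $g \ge 0$ is a function on the leaves, then
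\begin{equation} \label{eq:cs}
\E_P[g] \le s \sqrt{\E_\nu[g^2]}
\qquad \text{and} \qquad
\E_P[g] \le s \sqrt{\E_{P[q,q]}[g^2]} .
\end{equation}
\end{lemma}

\begin{proof}
For a node $v$, let $D_A(v)$ be the product of $R(ub)/R(u)$ over Alice's moves $u \to ub$ on the path to $v$. Let $D_B(v)$ be the product of $R(u)/R(ub)$ over Bob's moves. These are the factors by which $q$ reweights $p$. So on the leaves $D_A$, $D_B$ and $D_A D_B$ are densities of $P[q,p]$, $P[p,q]$ and $P[q,q]$ with respect to $\nu$, and
\[
\E_\nu[D_A] = \E_\nu[D_B] = \E_\nu[D_A D_B] = 1 .
\]
Consider the potential
\[
\phi(v) = V(v) - \ln D_A(v) + \ln D_B(v).
\]
A move of either party changes $V$ and that party's logarithmic term by opposite amounts. Hence $\phi$ always equals its initial value $\ln r$. At a leaf this says
\begin{equation} \label{eq:key}
r\, D_A = s^{\chi}\, D_B .
\end{equation}

Where Alice loses we have $D_A = D_B/(rs)$, so she loses with probability at most $\E_\nu[D_B]/(rs) = 1/(rs)$. Where Bob loses we have $D_B = r D_A/s$, which gives his bound.

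By~\eqref{eq:key}, $D_A/D_B \le s^2$. Thus $\E_\nu[D_A^2] \le s^2\, \E_\nu[D_A D_B] = s^2$, and the first inequality for $P[q,p]$ follows from Cauchy--Schwarz. For the second,
\[
\E_\nu[D_A g]^2 \le \E_\nu[D_A/D_B]\; \E_\nu[D_A D_B\, g^2] \le s^2\, \E_{P[q,q]}[g^2].
\]
The argument for $P[p,q]$ is the same.
\end{proof}

So one of the parties loses with probability at most $1/s$ against an opponent who follows $p$. This survives when $p$ only approximates the real opponent and the cheater only approximates $q$.

\begin{corollary} \label{cor:robust}
Suppose $\err(p) \le s^{-5}/2$, and let $a$ be a profile with
\begin{equation} \label{eq:close}
\Delta(P[a,p],P[q,p]) \le 1/s, \qquad \Delta(P[p,a],P[p,q]) \le 1/s .
\end{equation}
If $r \ge 1$, then Alice, following $a$ against the honest Bob, wins with a valid leaf with probability at least $1 - 4/s$. If $r \le 1$, the same holds for Bob.
\end{corollary}

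\begin{proof}
By symmetry assume $r \ge 1$. Put $\eta = \err(p)$ and $d(u) = |p(1|u) - p^*(1|u)|$, with $d = 0$ at leaves. Let $\Gamma(v)$ be the sum of $d$ along the path to $v$, including $v$. Then $\E_\mu[\Gamma] = \eta$, and coupling the moves one at a time gives $\Delta(\mu,\nu) \le \eta$.

Let $E$ be the set of leaves that are invalid or have $\Gamma > 1/s$. By Markov's inequality $\mu(E) \le s\eta$, so $\nu(E) \le (s+1)\eta \le s^{-4}$. By~\eqref{eq:cs}, $E$ has probability at most $1/s$ under $P[q,p]$. By Lemma~\ref{lem:potential} and~\eqref{eq:close}, a leaf $\ell$ drawn from $P[a,p]$ lies in $E$ or is lost by Alice with probability at most $3/s$.

Couple $\ell$, move by move, with a leaf $\ell'$ drawn from $P[a,p^*]$. The two paths split at $u$ with probability at most $P[a,p](u)\, d(u)$. Summed over the nodes with $\Gamma(u) \le 1/s$, this is at most $1/s$. If they split at any other node, then $\ell \in E$. So with probability at least $1-4/s$ we have $\ell' = \ell \notin E$ and Alice wins.
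\end{proof}

\section{Efficient Quantum Players} \label{sec:quantum}
To follow $q$ a cheater needs the values of $R$, which are defined by a recursion over the whole tree. A quantum cheater can estimate them directly.

\begin{theorem} \label{thm:quantum}
There is a protocol that is non-trivial against quantum polynomial time if and only if there is a function that is one-way against quantum polynomial time.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:blum} gives one direction and Lemma~\ref{lem:qattack} gives the other.
\end{proof}

We first describe the estimator. It works at every node, whether or not $p$ is a good predictor there.

\begin{lemma} \label{lem:estimate}
Suppose we are given a circuit for $\chi$ and a quantum circuit $S$ that on input $u$ samples $p(\cdot|u)$. For any node $v$, a quantum algorithm estimates $R(v)$ to within $\gamma$, with probability at least $1-\gamma$, in time polynomial in $m$, $s$, $1/\gamma$ and the sizes of the circuits.
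\end{lemma}

\begin{proof}
Identity~\eqref{eq:key} holds in the subtree below any node, so we may assume that $v$ is the root.

\emph{Two reflections.} By deferring measurements, write $S(u)$ as a unitary $C_u$ applied to a register in state $|0\rangle$, whose first qubit is then the output. Take $m$ such registers, and call their first qubits the move qubits. Let $U_i$ apply $C_u$ to register $i$, where $u$ is the content of the first $i-1$ move qubits, used only as controls. Put $U = U_m \cdots U_1$ and $\psi = U|0\rangle$.

A function $h$ on the leaves acts as a diagonal operator on the move qubits, and $\langle \psi, h\psi \rangle = \E_\nu[h]$. Let $F$ be the operator of $\chi$. Let $G$ negate each basis state whose last nonzero register belongs to a move of Bob, and fix all other basis states. Put $W = U G U^\dagger$. Both $F$ and $W$ are unitaries with polynomial size circuits, and $W\psi = \psi$.

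\emph{The action of $W$.} Suppose $h$ depends only on the first $i$ moves, and $\sum_b p(b|u) h(ub) = 0$ for all $u$ of length $i-1$. We claim that $W h\psi = h\psi$ if move $i$ is Alice's, and $W h\psi = -h\psi$ if it is Bob's.

Since $h$ commutes with $U_{i+1}, \dots, U_m$,
\[
U^\dagger h \psi = U_1^\dagger \cdots U_{i-1}^\dagger \,\big(U_i^\dagger h U_i\big)\, U_{i-1} \cdots U_1 |0\rangle .
\]
In this vector all registers after the $i$-th are zero. For each value $u$ of the controls, the operator in parentheses leaves register $i$ in a state whose amplitude on $|0\rangle$ is $\sum_b p(b|u) h(ub) = 0$. The remaining operators do not touch register $i$. So the vector is supported on basis states whose last nonzero register is $i$, and the claim follows.

The function $D_A - 1$ is the sum of the increments of $D_A$ along the path. These occur only at Alice's moves, and each has conditional mean zero under $p$. The same is true of $D_B - 1$ and Bob's moves. For $\alpha = D_A \psi$ and $\beta = D_B \psi$, the claim therefore gives
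\[
W\alpha = \alpha, \qquad W\beta = 2\psi - \beta .
\]

\emph{A series for $r$.} Let $\rho = (s-1)/(s+1)$. Checking the two values of $\chi$, we see that~\eqref{eq:key} implies
\[
r D_A - D_B = \rho\, \chi\, (r D_A + D_B).
\]
Put $\xi = r\alpha - \beta$. Then $W(\xi + 2\psi) = r\alpha + \beta$, and so $\xi = \rho F W (\xi + 2\psi)$. As $\rho < 1$ and $FW$ is unitary, $\xi = 2\sum_{k \ge 1} \rho^k (FW)^k \psi$. Finally $\langle \psi, \xi \rangle = r - 1$, so
\begin{equation} \label{eq:series}
r = 1 + 2 \sum_{k \ge 1} \rho^k\, \operatorname{Re} \big\langle \psi, (FW)^k \psi \big\rangle .
\end{equation}

Since $1 - \rho = 2/(s+1)$, the terms after the first $K = O(s \log(s/\gamma))$ contribute at most $\gamma/2$. Repeated Hadamard tests estimate each of the first $K$ real parts to within $\gamma/(4K)$, with total failure probability at most $\gamma$.
\end{proof}

\begin{lemma} \label{lem:qattack}
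If no function is one-way against quantum polynomial time, then for every protocol and every $c$ some quantum polynomial time cheater wins with probability greater than $1 - n^{-c}$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Take $s = \lceil 5n^c \rceil$. Lemma~\ref{lem:predict} gives a sampler $S$ whose profile $p$ has $\err(p) \le s^{-5}/2$ for infinitely many $n$.

At a node $u$, the cheater estimates $p(1|u)$ by sampling, and estimates $R(u0)$ and $R(u1)$ by Lemma~\ref{lem:estimate}. Since $R$ lies in $[1/s,s]$, the probability $q(1|u)$ is a $\mathrm{poly}(s)$-Lipschitz function of these three numbers. So in polynomial time he can follow a profile $a$ that is within $1/(2ms)$ of $q$ at every node. This profile satisfies~\eqref{eq:close}.

By Corollary~\ref{cor:robust}, for each of these $n$ either the cheating Alice or the cheating Bob wins with probability at least $1 - 4/s > 1 - n^{-c}$. One of the two does so infinitely often.
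\end{proof}

The attack also has a consequence for protocols with only classical security.

\begin{corollary} \label{cor:pp}
If some protocol is non-trivial against classical polynomial time, then either some function is one-way against classical polynomial time, or $\textsf{promise-BQP} \ne \textsf{promise-BPP}$. In particular $\textsf{PP} \not\subseteq \textsf{BPP}$.
\end{corollary}

\begin{proof}
Suppose neither alternative holds. Then the proof of Lemma~\ref{lem:qattack} applies, and its $a(1|u)$ is the acceptance probability of a polynomial size quantum circuit. Since the promise classes coincide, a classical polynomial time cheater can estimate this probability and follow a profile within $1/(2ms)$ of $a$ at every node. That profile still satisfies~\eqref{eq:close}, so the protocol is not non-trivial.

If $\textsf{PP} \subseteq \textsf{BPP}$, then $\textsf{NP} \subseteq \textsf{BPP}$, which excludes the first alternative. Every problem in $\textsf{promise-BQP}$ is solved by a language in $\textsf{PP}$~\cite{ADH}, which excludes the second.
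\end{proof}

\section{Exchanging Quantum Computation for Time} \label{sec:classical}
We now show that a classical cheater can carry out the same attack in quasi-polynomial time.

\begin{theorem} \label{thm:classical}
There is a protocol that is non-trivial against quasi-polynomial time if and only if there is a function that is one-way against quasi-polynomial time.

Moreover, suppose no function is one-way against classical polynomial time. Then for every protocol, every $c$ and every polynomial time computable $\varepsilon = \varepsilon(n) \in [n^{-c}, 1/2]$, some classical cheater running in time $n^{O(\log(1/\varepsilon))}$ wins with probability greater than $1-\varepsilon$ for infinitely many $n$.
\end{theorem}

\begin{proof}
Take $s = \lceil 6/\varepsilon \rceil$, and a sampler $S$ from Lemma~\ref{lem:predict} with $\err(p) \le s^{-5}/2$ infinitely often. Let both cheaters use the algorithm of Lemma~\ref{lem:cattack} below. The number $r$ does not depend on their coins. So by Corollary~\ref{cor:robust}, for each such $n$ one of them wins with probability at least $1 - 5/s > 1-\varepsilon$.

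The running time is $n^{O(\log(1/\varepsilon))}$ times that of $S$. This proves the second statement. If $S$ runs in quasi-polynomial time then so do the cheaters, and with Theorem~\ref{thm:blum} this proves the first.
\end{proof}

The algorithm raises $t$ from $0$ to $\ln s$ in steps of constant size, and after each step it corrects its approximation to $V_t$ once. We need a norm in which a step of constant size is small, however long the protocol is.

For a function $Z$ on the nodes, let $\E^Z_u$ denote expectation over a play that starts at $u$, follows $q^Z$, and ends at a leaf $\ell$. Sums over $v$ inside $\E^Z_u$ run over the inner nodes of this play, including $u$. For a function $c \ge 0$ on the inner nodes put
\[
M_Z(c) = \max_u \E^Z_u \Big[ \sum_v c(v) \Big].
\]
For a function $Y$ on the nodes, let $\overline{Y}(v)$ and $\var_Z Y(v)$ be the mean and the variance of $Y(vb)$ for $b \sim q^Z(\cdot|v)$. Define
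\[
\|Y\|_Z = \max\Big\{ \|Y\|_\infty,\ \sqrt{M_Z(\var_Z Y)} \Big\}.
\]
This is a norm, and $\|Y\|_Z \le \sqrt{m}\, \|Y\|_\infty$. The correction step is
\begin{equation} \label{eq:newton}
N_t Z(u) = Z(u) + \E^Z_u \Big[ \sum_v \big(\B Z(v) - Z(v)\big) + t\chi(\ell) - Z(\ell) \Big].
\end{equation}

\begin{lemma} \label{lem:norm}
The following hold for all $Z$, $Z'$ and $t \ge 0$.
\begin{enumerate}
\item[(a)] If $\|Z' - Z\|_Z \le 1/5$, then the norms $\|\cdot\|_Z$ and $\|\cdot\|_{Z'}$ are within a factor $4$ of each other.
\item[(b)] If $0 \le h \le 1/4$, then $\|V_{t+h} - V_t\|_{V_t} \le 2h$.
\item[(c)] If $\|V_t - Z\|_Z \le d \le 1/2$, then $\|V_t - N_t Z\|_Z \le 2d^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with two estimates. Let $\|Y\|_\infty \le 1/2$, and put
\[
\kappa(v) = \ln \sum_b q^Z(b|v)\, e^{\sigma(v)(Y(vb) - \overline{Y}(v))} = \mathrm{KL}\big(q^Z(\cdot|v)\,\|\,q^{Z+Y}(\cdot|v)\big).
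\]
From the definition of $\B$, and from $e^x \le 1 + x + x^2$ for $|x| \le 1$, we get
\begin{equation} \label{eq:local}
\B(Z+Y) = \B Z + \overline{Y} + \sigma\kappa, \qquad 0 \le \kappa \le \var_Z Y .
\end{equation}
Next, let $Y$ be any function with $\|Y\|_\infty \le y$ and $|Y - \overline{Y}| \le c$ at inner nodes. The expected increase of $Y^2$ in a move from $v$ is
\[
\var_Z Y(v) + \overline{Y}(v)^2 - Y(v)^2 \ge \var_Z Y(v) - 2y\,c(v).
\]
The total increase along a play is at most $y^2$, so
\begin{equation} \label{eq:qv}
M_Z(\var_Z Y) \le y^2 + 2y\, M_Z(c).
\end{equation}

(a) Apply~\eqref{eq:local} with $Y = Z'-Z$. By the chain rule, from any starting node the plays under $q^Z$ and $q^{Z'}$ have relative entropy at most $1/25$. By Pinsker's inequality their statistical distance is less than $1/4$.

Let $c \ge 0$ and $M = M_Z(c)$, so that $c \le M$ at every node. From any start, the sum of $c$ exceeds $4M$ with probability at most $1/4$ under $q^Z$, and hence at most $1/2$ under $q^{Z'}$. When it first exceeds $4M$ it is at most $5M$. Restarting from the next node gives $M_{Z'}(c) \le 5M + M_{Z'}(c)/2$, so $M_{Z'}(c) \le 10\, M_Z(c)$. The same argument gives $M_Z(c) \le 10\, M_{Z'}(c)$.

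At each node the two profiles are within a factor $e^{2/5} < 1.6$ of each other. A variance is the minimum over $z$ of the mean of $(Y-z)^2$, so the variances are within the same factor. The norms are therefore within a factor $\sqrt{16} = 4$.

(b) Let $Z = V_t$ and $Y = V_{t+h} - V_t$. The map $\B$ is monotone and commutes with adding constants, so $\|Y\|_\infty \le h$. By~\eqref{eq:local}, $|Y - \overline{Y}| \le \var_Z Y$. Then~\eqref{eq:qv} gives $M_Z(\var_Z Y) \le h^2 + M_Z(\var_Z Y)/2$, so $M_Z(\var_Z Y) \le 2h^2$.

(c) Apply~\eqref{eq:local} with $Y = V_t - Z$. At inner nodes it gives
\[
V_t = \B Z + \overline{V_t - Z} + \sigma\kappa, \qquad M_Z(\kappa) \le d^2 .
\]
By~\eqref{eq:newton}, $N_t Z = \B Z + \overline{N_t Z - Z}$ at inner nodes and $N_t Z = t\chi$ at leaves. So $Y' = V_t - N_t Z$ vanishes at leaves and satisfies $Y' = \overline{Y'} + \sigma\kappa$ elsewhere. Hence $\|Y'\|_\infty \le M_Z(\kappa) \le d^2$, and~\eqref{eq:qv} gives $M_Z(\var_Z Y') \le 3d^4$.
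\end{proof}

\begin{lemma} \label{lem:cattack}
Let $S$ be a classical sampler for $p$. There is a classical algorithm that first draws a random string and then follows a profile $a$ determined by that string. With probability at least $1-1/s$, the profile $a$ satisfies~\eqref{eq:close}. The algorithm takes $(ms)^{O(\log s)}$ steps, counting a call to $S$ or $\chi$ as one step.
\end{lemma}

\begin{proof}
Put $\delta_0 = 2^{-16}$, $\delta = \min\{\delta_0, s^{-2}/2\}$ and $\tau = \delta/(4\sqrt{m})$. Choose $0 = t_0 \le t_1 \le \dots \le t_L$ with $L = O(\log s)$ as follows. The sequence rises to $\ln s$ in steps $h_j = t_{j+1} - t_j \le \delta_0$, and then stays there for $\lceil \log_2(1/\delta) \rceil$ more steps. Let $Z_0 = 0 = V_0$, and suppose for now that we have functions $Z_j$ with
\begin{equation} \label{eq:approx}
\|Z_{j+1} - N_{t_{j+1}} Z_j\|_\infty \le \tau .
\end{equation}

\emph{Convergence.} Let $e_j = \|Z_j - V_{t_j}\|_{V_{t_j}}$. Assume $e_j \le \delta_0$, and put $x = e_j + 2h_j \le 3\delta_0$. By Lemma~\ref{lem:norm}(b), $Z_j - V_{t_{j+1}}$ has norm at most $x$ with respect to $V_{t_j}$. By two uses of (a), it has norm at most $4x$ with respect to $V_{t_{j+1}}$, and at most $16x$ with respect to $Z_j$. Applying (c), and then (a) to return to $V_{t_{j+1}}$, we get
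\[
e_{j+1} \le 4 \cdot 2\,(16x)^2 + \sqrt{m}\,\tau = 2^{11} x^2 + \delta/4 .
\]
This is at most $\delta_0$, so $e_j \le \delta_0$ for all $j$. When $h_j = 0$ it is at most $e_j/2 + \delta/4$. Hence $Z = Z_L$ satisfies $\|Z - V\|_V \le \delta$.

\emph{From the norm to the play.} Let $\kappa(v) = \mathrm{KL}(q(\cdot|v)\,\|\,q^Z(\cdot|v))$. By~\eqref{eq:local}, $M_V(\kappa) \le \delta^2$. Let $\kappa_1, \dots, \kappa_m$ be its values along a play, and let $g$ be their sum. We have $g^2 \le 2\sum_i \kappa_i \sum_{k \ge i} \kappa_k$. Conditioning on the $i$-th node gives $\E_{P[q,q]}[g^2] \le 2\delta^4$. By the chain rule and~\eqref{eq:cs},
\[
\mathrm{KL}\big(P[q,p]\,\|\,P[q^Z,p]\big) \le \E_{P[q,p]}[g] \le \sqrt{2}\, s\, \delta^2 .
\]
By Pinsker's inequality the statistical distance is at most $\delta\sqrt{s} \le 1/(2s)$. The same holds for Bob. So any profile within $1/(2ms)$ of $q^Z$ at every node satisfies~\eqref{eq:close}.

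\emph{Computing the $Z_j$.} As long as $e_j \le \delta_0$ we have $\|Z_j\|_\infty \le 1 + \ln s$. Then $q^{Z_j}(1|v)$ and $\B Z_j(v)$ are $8s^2$-Lipschitz functions of $p(1|v)$, which we can estimate by calling $S$. The random variable in~\eqref{eq:newton} is $O(m \log s)$ in absolute value. By simulating plays and using Hoeffding's inequality, we can therefore estimate $N_{t_{j+1}} Z_j(u)$ to within $\tau$, with failure probability at most $2^{-m-1}/(sL)$. This takes a fixed number $\mathrm{poly}(m,s)$ of calls to $S$, $\chi$ and $Z_j$.

Draw the coins of this estimator, including those of $S$, once for each $j$, and use the same coins for every $u$. The estimate is then a deterministic function of $u$, and we define $Z_{j+1}$ to be this function. By a union bound over the nodes and the $L$ levels, \eqref{eq:approx} holds for all $j$ with probability at least $1-1/s$.

A value of $Z_L$ is computed by a recursion of depth $L$ and branching $\mathrm{poly}(m,s)$. To move at $u$, the algorithm computes $Z_L(u0)$ and $Z_L(u1)$, estimates $p(1|u)$ with fresh coins, and samples a bit from a distribution within $1/(2ms)$ of $q^{Z_L}(\cdot|u)$.
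\end{proof}

\section{Black-Box Play} \label{sec:lower}
Can Lemma~\ref{lem:cattack} be improved to polynomial time? We show that it cannot. In this section the honest parties send uniform bits, so prediction is free, and $\chi$ is available only as an oracle.

\begin{theorem} \label{thm:lower}
Let $M$ be a sufficiently large odd integer, let $k \ge 1$, and put $m = 2Mk$. For every classical cheating Alice and cheating Bob that make at most $M^{k/13}$ queries, there is a balanced $\chi:\{0,1\}^m \to \{1,-1\}$ on which each of them loses to the honest opponent with probability at least $2^{-k-1}$.
\end{theorem}

So for small $\varepsilon \ge 1/\mathrm{poly}(m)$, winning with probability $1-\varepsilon$ takes $m^{\Theta(\log(1/\varepsilon))}$ classical queries in the worst case. By Section~\ref{sec:quantum}, polynomially many quantum queries suffice.

We build $\chi$ from \emph{blocks}. A block is a tree of $M$ rounds, each consisting of a move of Alice and a move of Bob. It has a type in $\{1,-1\}$. Its \emph{controller} is Alice for type $1$ and Bob for type $-1$. At each node of the controller, independently, the two outgoing edges receive the steps $+1$ and $-1$ in random order.

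Each leaf of the block thus determines a walk of $M$ steps from $0$. Stop this walk if it reaches $\pm H$, where $H = \lfloor M^{1/3} \rfloor$. The \emph{label} of the leaf is the sign of the final position, which is nonzero because $M$ is odd. In every fixed block, if the controller plays honestly then the label is uniform, whatever the other party does.

Let $T = \lfloor M^{1/12} \rfloor$.

\begin{lemma} \label{lem:block}
For any deterministic algorithm that queries at most $T$ labels of a random block, the laws of the answers under the two types are within statistical distance $\eta = O(M^{-1/6})$.
\end{lemma}

\begin{proof}
We generate one block of each type as the queries arrive. Suppose the path to a new query leaves the earlier paths in round $j$, with $j = 0$ for the first query. Its steps before round $j$ are already fixed. In each block, draw the step of round $j$ from its conditional law. All nodes of later rounds are new, and there we use the same fresh uniform steps in both blocks.

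Each block has the correct law. By induction on the queries, the walks $X$ and $X'$ of a queried leaf in the blocks of type $1$ and $-1$ differ by less than $2T$ at all times.

We give the algorithm the following artificial answers. If $X$ reaches $\pm(H-2T)$ within $M/2$ rounds, the answer is the sign it reaches first. Otherwise the leaf is \emph{slow} and the answer is $1$. Suppose $X$ first reaches $H - 2T$, and later reaches $H + 2T$ before returning to $0$. Then both $X$ and $X'$ reach $H$ before $-H$, so both labels equal the answer. The same holds with signs reversed. It remains to bound the probability that some query does not behave in this way.

A simple random walk stays in an interval of length $O(H)$ for $\lfloor M/2 \rfloor$ steps with probability $e^{-\Omega(M^{1/3})}$. Over all answer sequences the algorithm can query at most $2^T$ leaves. So the probability that any of these is slow is $e^{-\Omega(M^{1/3})}$.

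The answers, and hence the queries, do not depend on the steps that any walk $X$ takes after reaching $\pm(H-2T)$. So for each query that is not slow, those later steps form a simple random walk. It returns to $0$ before reaching distance $H+2T$ with probability at most $4T/(H+2T)$, and it does neither in time with probability $e^{-\Omega(M^{1/3})}$. The total over all queries is $O(T^2/H) = O(M^{-1/6})$.
\end{proof}

\begin{lemma} \label{lem:simulate}
Consider any collection of independent random blocks with fixed but unknown types. An algorithm that queries their labels can be simulated exactly by one that reads only their types. The expected number of types read is at most $\theta = O(M^{-1/12})$ times the expected number of queries.
\end{lemma}

\begin{proof}
On a query to a block, let $\pi_1$ and $\pi_{-1}$ be the probabilities of the answer $1$ under the two types, given the earlier answers from that block. Draw a uniform $\omega \in [0,1]$, and answer $1$ if $\omega$ is below the probability for the true type. The type has to be read only if $\omega$ lies between $\pi_1$ and $\pi_{-1}$. We also read it when the block receives its $(T+1)$-st query.

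Fix one block, and fix all randomness other than its values of $\omega$. The algorithm then acts on this block as a decision tree. Let $P_1(y)$ and $P_{-1}(y)$ be the probabilities of an answer sequence $y$ under the two types. For $i \le T$, the type is first read at query $i$ with probability at most
\[
\sum_{|y| = i-1} \min\{P_1(y),P_{-1}(y)\}\, |\pi_1(y) - \pi_{-1}(y)| .
\]
Each term is at most $|P_1(y)\pi_1(y) - P_{-1}(y)\pi_{-1}(y)| + |P_1(y) - P_{-1}(y)|$. So by Lemma~\ref{lem:block} the sum is at most $4\eta$.

If the block receives $Q$ queries, its type is therefore read with probability at most $4T\eta \Pr(Q \ge 1) + \Pr(Q > T) \le (4T\eta + 1/T)\,\E[Q]$. Now sum over the blocks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Stack $k$ layers of random blocks. The label of each leaf of a block is the type of the block attached below it, and the labels of the last layer define $\chi$. Every such $\chi$ is balanced.

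If the top block has type $1$, the honest Alice keeps control through each layer with probability $1/2$. So she wins with probability at least $2^{-k}$ against every Bob, for every such $\chi$. Likewise, if the top type is $-1$, every Alice loses to the honest Bob with probability at least $2^{-k}$.

Consider the test that runs the cheating Alice against the honest Bob and then queries the resulting leaf. It makes at most $2M^{k/13}$ queries. Apply Lemma~\ref{lem:simulate} to each layer, from the bottom up. The resulting simulation reads the top type with probability at most $2M^{k/13}\theta^k$, which is at most $2^{-k-1}$ for large $M$.

So even when the top type is $1$, the cheating Alice loses with probability at least $2^{-k} - 2^{-k-1} = 2^{-k-1}$ on average over $\chi$. Fix a $\chi$ with top type $1$ for which she loses at least this often. On the same $\chi$, the cheating Bob loses with probability at least $2^{-k}$.
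\end{proof}

Theorem~\ref{thm:lower} is not an oracle separation between coin flipping and one-way functions, since it does not give the cheater an inverter for functions that themselves query $\chi$.

\section{Conclusions}
Against quantum polynomial time, and against classical quasi-polynomial time, coin flipping with any non-trivial bias is equivalent to one-way functions. In both settings, a protocol with bias $1/2 - 1/\mathrm{poly}(n)$ therefore implies one with negligible bias. Against classical polynomial time our attack falls short by a factor $\log(1/\varepsilon)$ in the exponent, and no black-box use of the predictor can remove this factor.

The following questions remain open.
\begin{itemize}
\item Does non-trivial security against classical polynomial time imply one-way functions? By Corollary~\ref{cor:pp}, a negative answer would require a superpolynomial quantum speedup in a world without them.
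\item Does the lower bound of Theorem~\ref{thm:lower} persist when the cheater also has an $\textsf{NP}^{\chi}$ oracle?
\item Is there an analogue of identity~\eqref{eq:key} for strong coin flipping with quantum messages?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{ADH} L.~Adleman, J.~DeMarrais and M.-D.~Huang. Quantum computability. \emph{SIAM J. Comput.} 26(5), 1997.

\bibitem{BHT} I.~Berman, I.~Haitner and A.~Tentes. Coin flipping of any constant bias implies one-way functions. \emph{J. ACM} 65(3), 2018. Preliminary version in STOC 2014. arXiv:2105.01400.

\bibitem{Blum} M.~Blum. Coin flipping by telephone. \emph{CRYPTO}, 1981.

\bibitem{BF} M.~Budinich and L.~Fortnow. Repeated matching pennies with limited randomness. arXiv:1102.1096, 2011.

\bibitem{CHKT} S.~Chakraborty, J.~Hulett, D.~Khurana and K.~Tomer. Non-trivial zero-knowledge implies one-way functions. arXiv:2602.17651, 2026.

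\bibitem{EM} D.~Eyre and G.~Milton. A fast numerical scheme for computing the response of composites using grid refinement. \emph{Eur. Phys. J. Appl. Phys.} 6, 1999.

\bibitem{GLSS} D.~Gavinsky, T.~Lee, M.~Santha and S.~Sanyal. A composition theorem for randomized query complexity via max-conflict complexity. \emph{ICALP}, 2019.

\bibitem{Grill} J.-B.~Grill, O.~Darwiche Domingues, P.~M\'enard, R.~Munos and M.~Valko. Planning in entropy-regularized Markov decision processes and games. \emph{NeurIPS}, 2019.

\bibitem{HO} I.~Haitner and E.~Omri. Coin flipping with constant bias implies one-way functions. \emph{SIAM J. Comput.} 43(2), 2014.

\bibitem{HILL} J.~H\r{a}stad, R.~Impagliazzo, L.~Levin and M.~Luby. A pseudorandom generator from any one-way function. \emph{SIAM J. Comput.} 28(4), 1999.

\bibitem{IL} R.~Impagliazzo and M.~Luby. One-way functions are essential for complexity based cryptography. \emph{FOCS}, 1989.

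\bibitem{IJ} T.~Ito and S.~Jeffery. Approximate span programs. \emph{ICALP}, 2016.

\bibitem{JK} S.~Jeffery and S.~Kimmel. Quantum algorithms for graph connectivity and formula evaluation. \emph{Quantum} 1, 2017. arXiv:1704.00765.

\bibitem{MPS} H.~Maji, M.~Prabhakaran and A.~Sahai. On the computational complexity of coin flipping. \emph{FOCS}, 2010.

\bibitem{Mochon} C.~Mochon. Quantum weak coin flipping with arbitrarily small bias. arXiv:0711.4114, 2007.

\bibitem{Naor} M.~Naor. Bit commitment using pseudorandomness. \emph{J. Cryptology} 4(2), 1991.

\bibitem{Tev} R.~Tevzadze. Solvability of backward stochastic differential equations with quadratic growth. \emph{Stochastic Process. Appl.} 118(3), 2008.

\bibitem{Yao} A.~Yao. Theory and applications of trapdoor functions. \emph{FOCS}, 1982.

\bibitem{ZKH} B.~Zhan, S.~Kimmel and A.~Hassidim. Super-polynomial quantum speed-ups for Boolean evaluation trees with hidden structure. \emph{ITCS}, 2012. arXiv:1101.0796.

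\end{thebibliography}

\end{document}
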